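\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\theoremstyle{remark}
\newtheorem{claim}{Claim}
\newcommand{\BH}{\mathbb H}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BF}{\mathbb F}
\newcommand{\CS}{\mathcal S}
\newcommand{\CN}{\mathcal N}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}

\title[The rank of hyperbolic mapping tori]{The rank of hyperbolic mapping tori:\\ a sharp bound on the power of the monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every pseudo-Anosov map $F$ of a closed surface of genus $g$ and every $n\ge Cg^2$, the fundamental group of the mapping torus of $F^n$ has rank $2g+1$ and a single Nielsen class of minimal generating sets. The constant $C$ is universal and the order $g^2$ is optimal. The same conclusion holds for any monodromy with translation distance at least $Cg^5$ in the curve complex.
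\end{abstract}

\maketitle

\section{Introduction}

The \emph{rank} of a group is the least size of a generating set. It is easy to bound from above and hard to bound from below. For hyperbolic 3--manifolds, the usual geometric approach to lower bounds is an induction over the edges of a graph carrying the generators, and the constants deteriorate at each step. In this note we replace that induction by an area estimate which is linear in the rank, and apply it to manifolds fibering over the circle.

Let $\Sigma_g$ be a closed orientable surface of genus $g\ge2$ and $M(F)$ the mapping torus of an orientation preserving mapping class $F$. The fibration induces a homomorphism $\pi\colon\pi_1(M(F))\to\BZ$ whose kernel, the \emph{fiber subgroup}, is a copy of $\pi_1(\Sigma_g)$. A generating set of $\pi_1(M(F))$ is \emph{standard} if it consists of $2g$ generators of the fiber subgroup and one more element. Souto \cite{Souto} proved that if $F$ is pseudo-Anosov and $n$ exceeds some $n_F$, then $\pi_1(M(F^n))$ has rank $2g+1$ and its minimal generating sets are standard up to Nielsen equivalence. His proof gives no estimate for $n_F$. We determine the order of growth of the best bound valid for all $F$.

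\begin{theorem}\label{main}
There is a universal constant $C$ such that for all $g\ge2$, every pseudo-Anosov mapping class $F$ of $\Sigma_g$ and all $n\ge1$,
$$\rank(\pi_1(M(F^n)))\ge\min\Big\{2g+1,\ \frac n{Cg}\Big\}.$$
If $n\ge Cg^2$, then the rank is $2g+1$ and every generating set of minimal cardinality is Nielsen equivalent to a standard one.

Conversely, there is $c>0$ such that for every large $g$ there are a pseudo-Anosov mapping class $F$ of $\Sigma_g$ and $n\ge cg^2$ with $\rank(\pi_1(M(F^n)))\le 2g$.
\end{theorem}

Here two ordered generating sets with $r$ elements are \emph{Nielsen equivalent} if the associated epimorphisms from the free group $\BF_r$ differ by an automorphism of $\BF_r$. Minimal generating sets of $\pi_1(\Sigma_g)$ form one Nielsen class \cite{Zieschang,Louder}, and hence so do the standard generating sets. Thus:

\begin{cor}
If $F$ is pseudo-Anosov and $n\ge Cg^2$, then $\pi_1(M(F^n))$ has exactly one Nielsen class of minimal generating sets.\qed
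\end{cor}

Souto's theorem was extended by Biringer \cite{Biringer} to all but finitely many $\epsilon$--thick bundles of given genus. The strongest earlier result we know is due to Biringer and Souto \cite{BS}. They obtain the same conclusion for $M(F)$ whenever the translation distance $\tau(F)=\min_\alpha d(\alpha,F\alpha)$ in the curve complex exceeds some $L(g)$. By \cite{GT}, this implies that $n_F$ can be taken to depend only on $g$. They give no bound for $L(g)$, and remark that their argument would produce a large one. Our method gives a polynomial.

\begin{theorem}\label{curves}
There is a universal constant $C$ such that if $\tau(F)\ge Cg^5$, then $\pi_1(M(F))$ has rank $2g+1$ and every generating set of minimal cardinality is Nielsen equivalent to a standard one.
\end{theorem}

We do not claim that the exponent $5$ is optimal. For Heegaard genus a linear bound suffices, by Bachman and Schleimer \cite{BaSc}, and we have not been able to prove this for rank. Theorem \ref{main} does not follow from such a statement, since $\tau(F^n)$ can be of order $n/g^2$ \cite{GT}.

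In Section \ref{sec:carrier} we enlarge a graph carrying $r$ generators, one geodesic simplex at a time, until it covers the manifold. In Section \ref{sec:cores} we enclose each stage in an almost mean convex domain. Such a domain has a negatively curved metric, and the subgroup carried by the graph has a convex core whose boundary has area $O(r)$. Because this area is small, the next domain can be chosen only slightly larger. The area bound is derived afresh at each stage, so no error accumulates. In Section \ref{sec:screens} we test these cores against a family of fibers, which we construct in Section \ref{sec:tori}. The theorems are proved in Section \ref{sec:proof}.

The area estimate does not use the fibration, and it also yields the following. We write $h(M)$ for the Cheeger constant.

\begin{theorem}\label{cheeger}
There is a universal constant $C$ such that, if $M$ is a closed orientable hyperbolic 3--manifold and $r=\rank(\pi_1(M))$, then $h(M)\vol(M)\le Cr$ and every embedded ball in $M$ has radius at most $\log r+C$.
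\end{theorem}

White \cite{White} bounded the minimal injectivity radius in terms of the rank. McMullen asked for a bound on all embedded balls, and Biringer and Souto \cite{BSthick} gave one for thick manifolds. With Heegaard genus in place of rank, the two inequalities are due to Lackenby \cite{Lackenby} and to Bachman, Cooper and White \cite{BCW}. The first one shows that rank grows linearly in expanding families of covers; see \cite{AN} for this problem.

Several ingredients are borrowed. Carrier graphs and convex hulls of subgroups are the tools of \cite{White,KW,Souto,BS}. Changing the metric on a submanifold and estimating a convex core in a cover is an idea from Agol's proof of tameness \cite{Agol}, where the estimate is Kleiner's \cite{Kleiner}. For deformations of a metric near a mean convex boundary, compare Sha \cite{Sha}. Polynomial comparisons between the curve complex and hyperbolic geometry appear in \cite{APV}. Our examples elaborate on a remark about fibered cones in \cite{BS}.

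\section{Generating sets and carrier complexes}\label{sec:carrier}

Let $M=\BH^3/G$ be a closed orientable hyperbolic 3--manifold.

\medskip\noindent
\textbf{Convention.} We fix a generating set $\CS=(g_1,\dots,g_r)$ of $G$ of minimal cardinality, with associated epimorphism $\phi\colon\BF_r\to G$. Note that $r\ge2$. The letters $C$ and $c$ denote universal positive constants which may change from line to line, and $\CN_t$ denotes a $t$--neighborhood.
\medskip

Grushko's theorem \cite{LS} says that an epimorphism $\BF_r\to A*B$ is the free product of epimorphisms onto $A$ and $B$, for some splitting of $\BF_r$. This gives:

\begin{lemma}\label{grushko}
If $\phi$ factors through an epimorphism $\BF_r\to A*B$, then $\CS$ is Nielsen equivalent to the image of a tuple $(\CS_A,\CS_B)$, where $\CS_A$ generates $A$ and $\CS_B$ generates $B$.\qed
\end{lemma}

A map from a simplex to $M$ is \emph{straight} if its lift to $\BH^3$ is obtained from the vertices by iterated geodesic coning. It may be degenerate.

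\begin{lemma}\label{complexes}
There are finite complexes $X_0\subset X_1\subset\dots\subset X_m$ and a surjective map $f\colon X_m\to M$ with the following properties.
\begin{enumerate}
\item $X_0$ consists of $r$ circles, mapped to closed geodesics, and of $r-1$ arcs joining them, mapped to geodesic segments. The map $f_*\colon\pi_1(X_0)\to G$ is $\phi$.
\item $X_k$ is obtained from $X_{k-1}$ by attaching a triangle or a tetrahedron $\sigma_k$ along a tree of edges containing all its vertices, and $f|_{\sigma_k}$ is straight.
\end{enumerate}
In particular $\pi_1(X_k)=\BF_r$ for all $k$.
\end{lemma}

\begin{proof}
Choose a point $v_i$ on the axis of $g_i$. Form $X_0$ from the quotients of these axes and the segments $[v_1,v_i]$, with base point $v=v_1$. Since the limit set of $G$ is the whole sphere, there is a finite set $E\subset G$ such that the convex hull of $\{v\}\cup Ev$ contains a fundamental domain. This hull is the union of the tetrahedra spanned by $v$ and three points of $Ev$.

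For $\gamma\in E$, some edge loop of $X_0$ lifts to a broken geodesic with vertices $v=y_0,y_1,\dots,y_j=\gamma v$. Attach successively the triangles $y_0y_iy_{i+1}$ along $[y_0,y_i]\cup[y_i,y_{i+1}]$. The resulting complex has an edge which lifts to $[v,\gamma v]$. Having done this for all $\gamma\in E$, attach each of the tetrahedra along its three edges at $v$.
\end{proof}

\section{Mean convex domains and convex cores}\label{sec:cores}

\begin{defi}
A \emph{core} is a compact connected smooth 3--manifold $Y$ with a local isometry $\iota\colon Y\to M$ such that $\phi$ factors as an epimorphism $\BF_r\to\pi_1(Y)$ followed by $\iota_*$, and
$$\area(\partial Y)\le8\pi r.$$
We write $|Y|$ for the image of the interior of $Y$. We also regard the empty set as a core.
\end{defi}

The set $|Y|$ is open and its frontier lies in $\iota(\partial Y)$, so its perimeter satisfies $\Per(|Y|)\le8\pi r$. Note that $M$ itself is a core. The following is our main tool.

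\begin{prop}\label{exhaustion}
There is a sequence of cores $\emptyset=Y_{-1},Y_0,\dots,Y_l=M$ such that
$$\vol\big(|Y_k|\setminus|Y_{k-1}|\big)\le40r\qquad\text{for all }k.$$
\end{prop}

For us the mean curvature of the boundary of a domain is the sum of the principal curvatures, with the sign that makes it positive for a ball.

\begin{lemma}\label{hull}
Let $U\subset M$ be an open set of finite perimeter and $K\subset U$ compact. There is a compact domain $V\subset M$ containing $K$ in its interior, whose boundary is smooth (possibly empty) with mean curvature at least $-1$, and such that $\vol(V\setminus U)\le\Per(U)$.
\end{lemma}

\begin{proof}
Choose $\rho$ less than the injectivity radius of $M$ with $\CN_{2\rho}(K)\subset U$. A ball $B$ of radius $\rho$ carries a vector field of norm at most $1$ which extends the outer unit normal, with divergence at most some $\Lambda=\Lambda(\rho)$. By the divergence theorem, every set $V$ of finite perimeter satisfies
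\begin{equation}\label{ball}
\Per(V\cup B)\le\Per(V)+\Lambda\vol(B\setminus V).
\end{equation}
Take a smooth function $\psi\le1$ with $\psi=1$ outside $U$ and $\psi<-\Lambda$ on $\CN_\rho(K)$. Let $V$ minimize $\Per(V)+\int_V\psi$ among all sets of finite perimeter. A minimizer exists, and in dimension three it is a domain with smooth boundary of mean curvature $-\psi\ge-1$; see \cite{Maggi,FMorgan}. By \eqref{ball}, it contains every ball of radius $\rho$ centered in $K$. Comparing $V$ with $V\cap U$ gives
$$\vol(V\setminus U)\le\Per(V\cap U)-\Per(V)\le\Per(U).\qedhere$$
\end{proof}

\begin{lemma}\label{metric}
Let $V\subsetneq M$ be a compact connected domain whose boundary is smooth with mean curvature at least $-1$, and let $K$ be a compact subset of the interior $V^\circ$. There is a smooth function $u$ on $V^\circ$, vanishing near $K$, such that $e^{2u}$ times the hyperbolic metric is complete and has pinched negative sectional curvature $\kappa$, with
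$$e^{2u}\kappa\le-\tfrac12.$$
In this metric $V^\circ$ deformation retracts to a compact domain with convex boundary.
\end{lemma}

\begin{proof}
Let $s$ be the distance to $\partial V$, let $\nu=-\nabla s$, and let $A=\nabla\nu$ be the second fundamental form of the level sets. Choose $s_0$ and $\Lambda$ so that the collar $\{s\le s_0\}$ misses $K$, and on it $s$ is smooth, $\tr A\ge-\sqrt2$ and $\|A\|\le\Lambda$. Choose a smooth function $a\ge0$ on $(0,\infty)$ such that $a(s)=1/s$ near $0$, $a(s)=0$ for $s\ge s_0/2$, and $a(s)e^{(\Lambda+2)s}$ is non-increasing. Then $a'+(\Lambda+2)a\le0$. Setting $u=\int_s^\infty a$, we have
$$\nabla u=a\nu,\qquad\Hess u=-a'\,ds^2+aA.$$
Let $\Pi$ be a tangent plane whose normal makes an angle $\vartheta$ with $\nu$. The trace of $A$ on $\Pi$ differs from $\tr A$ by at most $\Lambda\sin^2\vartheta$. The formula for a conformal change of metric gives
\begin{align*}
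e^{2u}\kappa(\Pi)&=-1-\tr_\Pi\Hess u-a^2\cos^2\vartheta\\
&\le-1+\big(a'+(\Lambda+\sqrt2)a\big)\sin^2\vartheta+\big(\sqrt2\,a-a^2\big)\cos^2\vartheta\le-\tfrac12.
\end{align*}
Near $\partial V$ the factor $e^{2u}$ is a constant multiple of $s^{-2}$, and the first line equals $-s^{-2}+O(s^{-1})$. So the metric is complete and $\kappa$ tends to a negative constant at infinity. The new shape operator of a level set is $e^{-u}(A+a)$, which is positive for small $s$.
\end{proof}

\begin{lemma}\label{core}
Let $V$ be as in Lemma \ref{metric} and suppose that $f(X_k)\subset V^\circ$. Then there is a core $Y$ with $f(X_k)\subset|Y|\subset V$.
\end{lemma}

\begin{proof}
Give $V^\circ$ the metric of Lemma \ref{metric} for $K=f(X_k)$, and choose $b$ with $\kappa\ge-b^2$. Let $\Gamma$ be the image of $\pi_1(X_k)=\BF_r$ in $\pi_1(V)$. It surjects onto $G$, so it is not elementary. Let $\widehat V\to V^\circ$ be the corresponding cover and $Z\subset\widehat V$ its convex core. Thus $Z=\widetilde Z/\Gamma$, where $\widetilde Z$ is the smallest non-empty closed convex $\Gamma$--invariant subset of the universal cover.

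\begin{claim}
$Z$ is compact and contains the lift of $X_k$ to $\widehat V$.
\end{claim}

The group $\pi_1(V)$ acts convex cocompactly on a negatively pinched Hadamard manifold. Hence it is word hyperbolic, and $V$ is irreducible and atoroidal. Since $\partial V\ne\emptyset$, Thurston's hyperbolization theorem realizes $\pi_1(V)$ as a convex cocompact Kleinian group of infinite covolume. By another theorem of Thurston, finitely generated subgroups of such a group are convex cocompact; see \cite{JMorgan} for both results. So $\Gamma$ is quasi-convex in $\pi_1(V)$. In pinched negative curvature the convex hull of a quasi-convex set lies in a bounded neighborhood of that set \cite{Bowditch}. Therefore $Z$ is compact.

Now $Z$ contains every closed geodesic of $\widehat V$, and every geodesic segment with endpoints in $Z$. The metric has not been changed near $f(X_k)$. By Lemma \ref{complexes} it follows that $Z$ contains the lift of $X_0$, and then inductively the lifts of $\sigma_1,\dots,\sigma_k$. This proves Claim 1.

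\medskip
For $t>0$ let $Z_t$ be the closed $t$--neighborhood of $Z$. It is a compact convex manifold with fundamental group $\Gamma$. Its boundary is of class $C^{1,1}$, so it has principal curvatures $0\le\lambda_1\le\lambda_2$ almost everywhere. The next step follows Kleiner \cite{Kleiner}; see also the appendix of \cite{Agol}.

\begin{claim}
There is $t>0$ with $\int_{\partial Z_t}\lambda_1\lambda_2\le\frac12$.
\end{claim}

We show first that $\lambda_1\le b^2t$ at each point $x$ where $\partial Z_t$ is twice differentiable. Suppose not, and work in the universal cover. Choose a smooth surface tangent to $\partial Z_t$ at $x$ whose second fundamental form there lies strictly between $b^2t$ and that of $\partial Z_t$. Near $x$ it has $Z_t$ on its inner side. Let $p\in\widetilde Z$ be the point nearest to $x$. Our surface is strictly less curved at $x$ than the sphere of radius $t$ about $p$, so it has no focal point on $[x,p]$. The parallel surface through $p$ is therefore smooth near $p$ and has $\widetilde Z$ locally on its inner side. By the Riccati equation, the least principal curvature drops by at most $b^2t$ on the way from $x$ to $p$. So the parallel surface is strictly convex at $p$.

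Consequently there is a convex function $w$ on a small closed ball $B$ about $p$ with $w(p)=0$ and $w<0$ on the rest of $\widetilde Z\cap B$. For small $\xi>0$ the cap $\widetilde Z\cap\{w>-\xi\}$ stays away from $\partial B$. Remove all $\Gamma$--translates of this cap from $\widetilde Z$. What remains is non-empty, closed and invariant. It is also convex, because a geodesic entering and leaving the cap would violate the convexity of $w$. This contradicts the minimality of $\widetilde Z$.

Thus $\int_{\partial Z_t}\lambda_1\lambda_2\le b^2t\,I(t)$, where $I(t)=\int_{\partial Z_t}(\lambda_1+\lambda_2)$. The divergence theorem, applied to the gradient of the distance to $Z$, gives $\int_0^1I(t)\,dt\le\area(\partial Z_1)<\infty$. So $tI(t)$ takes arbitrarily small values. This proves Claim 2.

\medskip
Approximate $\partial Z_t$ in $C^1$ and in $W^{2,2}$ by a smooth surface. It bounds a domain $Y$, isotopic to $Z_t$ and containing $Z$ in its interior, with $\int_{\partial Y}\lambda_1\lambda_2\le1$. Since $\pi_1(Y)=\Gamma$ is generated by $r$ elements, we have $\chi(\partial Y)=2\chi(Y)\ge2-2r$. The inequality $e^{2u}\kappa\le-\frac12$, the Gauss equation and the Gauss--Bonnet theorem now give
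$$\tfrac12\area_{\rm hyp}(\partial Y)\le\int_{\partial Y}-\kappa=\int_{\partial Y}\lambda_1\lambda_2-2\pi\chi(\partial Y)\le1+4\pi(r-1)\le4\pi r,$$
where the integrals refer to the new metric. So $Y$, with the hyperbolic metric and the restriction of the covering map, is the required core.
\end{proof}

\begin{proof}[Proof of Proposition \ref{exhaustion}]
We construct cores $Y_k$ with $f(X_k)\subset|Y_k|$. Let $O_0$ be an open neighborhood of $f(X_0)$ with perimeter and volume at most $1$. A straight simplex has volume less than $2$ and its faces have total area at most $4\pi$. So for $k\ge1$ the set $f(\sigma_k)$ has an open neighborhood $O_k$ with volume at most $2$ and perimeter at most $4\pi+1$.

Given $Y_{k-1}$, apply Lemma \ref{hull} to $U=|Y_{k-1}|\cup O_k$ and $K=f(X_k)$. Let $V$ be the component containing $K$ of the resulting domain. Then
$$\vol\big(V\setminus|Y_{k-1}|\big)\le\Per(U)+\vol(O_k)\le8\pi r+4\pi+3\le40r.$$
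If $V=M$, set $Y_k=M$ and stop. Otherwise let $Y_k$ be given by Lemma \ref{core}. Since $f(X_m)=M$, the process stops.
\end{proof}

\section{Screens}\label{sec:screens}

A \emph{tube} is an embedded closed metric neighborhood of a closed geodesic. Let $20\delta$ be a Margulis constant for the injectivity radius. Discard the Margulis tubes of radius less than $7\delta$ and reduce the radius of the others by $6\delta$. We obtain finitely many tubes such that:
\begin{itemize}
\item they have radius at least $\delta$, and their closed $5\delta$--neighborhoods are disjoint tubes;
\item the injectivity radius is at least $10\delta$ on the complement $W$ of their interiors.
\end{itemize}
We call any such $W$ a \emph{thick part}. The preimage of a thick part in a finite cover is again a thick part.

From now on $M$ is a hyperbolic mapping torus with fiber $\Sigma_g$, so $r\le2g+1$, and $W$ is a thick part. A \emph{fiber map} is a map $\Sigma_g\to M$ inducing an isomorphism onto the fiber subgroup $\ker\pi$.

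\begin{defi}
A \emph{screen} is a compact connected polyhedron $P\subset W$ for which there is a finite union $\Delta$ of disjoint properly embedded disks in the tubes, with $\partial\Delta\subset P$, such that $P\cup\Delta$ contains the image of a fiber map. Screens $P_1,\dots,P_q$ have \emph{congestion} at most $\mu$ if no point of $M$ lies in more than $\mu$ of the sets $\CN_\delta(P_j)$.
\end{defi}

The image of $\pi_1(P)$ in $G$ contains $\ker\pi$, since attaching disks adds no generators. Every loop disjoint from $P\cup\Delta$ lies in $\ker\pi$, since the image of a fiber map is dual to $\pm\pi$. After an isotopy we may assume that, within distance $\delta/2$ of $W$, the disks consist of radial segments.

\begin{prop}\label{criterion}
There is a universal constant $C_0$ with the following property. If $M$ contains $q\ge C_0\mu r$ screens with congestion at most $\mu$, then $\CS$ is Nielsen equivalent to a standard generating set. In particular $r=2g+1$.
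\end{prop}

Set $\epsilon=\delta/100$ and let $\eta>0$ be a universal constant, small enough for what follows. Until the end of the proof of Lemma \ref{both}, the constants $C$ do not depend on $\eta$. A screen $P$ is \emph{clear} for a core $Y$ if
$$\area\big(\partial Y\cap\iota^{-1}(\CN_\delta(P))\big)\le\eta.$$
In this case the relative isoperimetric inequality shows that, for each $x\in P$, one of the sets $B(x,\delta)\cap|Y|$ and $B(x,\delta)\setminus|Y|$ has volume at most $C\eta^{3/2}\le\eta$. As $P$ is connected, it is the same one for all $x$. We call the clear screen $P$ \emph{empty} in the first case and \emph{full} in the second. An empty screen and a full one are at distance at least $\delta$, for otherwise two of these balls would share a ball of radius $\delta/2$.

\begin{lemma}\label{both}
If some core $Y$ has both an empty screen $P$ and a full screen $P'$, then $\CS$ is Nielsen equivalent to a standard generating set.
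\end{lemma}

\begin{proof}
\setcounter{claim}{0}
We use $P$ to cut $Y$, and $P'$ to find the fiber subgroup in one of the pieces.

\begin{claim}
There is a compact set $K\subset M$ such that:
\begin{enumerate}
\item[(a)] every loop in $M\setminus K$ lies in $\ker\pi$;
\item[(b)] $K\cap\iota(Y)$ is contained in a finite disjoint union of embedded closed balls and disks;
\item[(c)] $K\cap\CN_{4\epsilon}(W)\subset\CN_{6\epsilon}(P)$.
\end{enumerate}
\end{claim}

Take a maximal $\epsilon$--separated subset of $P$. For each of its points $p$, the coarea formula provides a sphere $S_p$ about $p$, with radius in $[2\epsilon,3\epsilon]$ and transverse to $\iota|_{\partial Y}$, such that
\begin{gather*}
\operatorname{length}\big(\partial Y\cap\iota^{-1}(S_p)\big)\le\tfrac3\epsilon\area\big(\partial Y\cap\iota^{-1}(B(p,3\epsilon))\big),\\
\area(S_p\cap|Y|)\le\tfrac{3\eta}\epsilon.
\end{gather*}
The balls $B(p,3\epsilon)$ have bounded overlap, so the curves $\partial Y\cap\iota^{-1}(S_p)$ have total length at most $C\eta$.

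Two intersecting metric balls lie in one whose radius is the sum of their radii. Merging repeatedly, we cover the images of these curves by round disks which are disjoint on each $S_p$, and whose radii have total sum at most $C\eta$. The complement of the disks in $S_p$ is connected, misses $\iota(\partial Y)$, and has area greater than $3\eta/\epsilon$. So it misses $\iota(Y)$. Merging again, this time in $M$, we cover $\iota(Y)\cap\bigcup_pS_p$ by disjoint closed balls $B_i$ of total radius at most $C\eta\le\epsilon/10$.

An ambient isotopy supported in slightly larger disjoint balls pushes the disks $\Delta$ of $P$ off all the $B_i$. Its final map $\Phi$ moves points by less than $\epsilon$. Let
$$K=\Phi(\Delta)\cup\bigcup_pS_p.$$
The balls bounded by the spheres $S_p$ cover $\Phi(P)$. So a loop missing $K$ either lies in one of these balls or misses $\Phi(P\cup\Delta)$. This proves (a). Property (b) holds because $K\cap\iota(Y)\subset\Phi(\Delta)\cup\bigcup B_i$, and (c) holds because $\Delta$ is radial near $W$.

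\begin{claim}
There is a finite connected graph $\Theta$ and a map $\Theta\to\CN_{4\epsilon}(P')$, with image in $|Y|\setminus\iota(\partial Y)$, such that the image of $\pi_1(\Theta)$ in $G$ contains $\ker\pi$.
\end{claim}

Take a maximal $\epsilon$--separated subset of $P'$. For each of its points $p$ choose $x_p\in B(p,\epsilon)$ uniformly and independently at random. Let $\Theta$ have these vertices, with an edge mapped to the short geodesic $[x_p,x_{p'}]$ whenever $d(p,p')\le3\epsilon$. This graph is connected, and every loop in $P'$ is homotopic in $M$ to an edge loop. So $\Theta$ carries $\ker\pi$.

The segment $[x_p,x_{p'}]$ lies in $B(p,4\epsilon)$. The line containing it has bounded density with respect to the invariant measure on lines. By Crofton's formula, the segment meets $\iota(\partial Y)$ with probability at most
$$C\area\big(\partial Y\cap\iota^{-1}(B(p,4\epsilon))\big).$$
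Summing over the edges, $\Theta$ meets $\iota(\partial Y)$ with probability at most $C\eta$. Since $P'$ is full, any one given vertex lies outside $|Y|$ with probability at most $C\eta$. So for some choice the image of $\Theta$ misses $\iota(\partial Y)$ and meets $|Y|$. Being connected, it then lies in $|Y|$. This proves Claim 2.

\medskip
Since $d(P,P')\ge100\epsilon$, property (c) shows that $\Theta$ misses $K$. By (b), we can choose a neighborhood $O$ of $K$, disjoint from $\Theta$, such that $O\cap\iota(Y)$ lies in a disjoint union of simply connected open sets. By (a), there is a smooth map $\theta\colon M\to\mathbb S^1$ which induces $\pi$ and is constant outside $O$. Let $Q\subset Y$ be the preimage of a different value which is regular for $\theta\circ\iota$ and for its restriction to $\partial Y$. Then $Q$ is a properly embedded two-sided surface, and the fundamental group of each of its components has trivial image in $G$.

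Cutting $Y$ along $Q$ expresses $\pi_1(Y)$ as the fundamental group of a graph of groups whose vertex groups map into $\ker\pi$. Replace each vertex group by its image in $G$. This kills the edge groups. We obtain a quotient of $\pi_1(Y)$, through which $\iota_*$ factors, which is the free product of these images and a free group.

The pull-back of $\iota$ to $\Theta$ is a non-empty finite covering, because $Y$ is compact and $\Theta$ lies in $|Y|\setminus\iota(\partial Y)$. A component of this covering maps into $Y\setminus Q$. Hence our quotient has the form $A*B$, where $A$ maps isomorphically onto a subgroup of some finite index $d$ in $\ker\pi$. The factor $B$ is non-trivial, since $A*B$ surjects onto $G$.

Now apply Lemma \ref{grushko}. The group $A$ is a closed surface group of rank $d(2g-2)+2$, so
$$2g+1\ge r=\#\CS_A+\#\CS_B\ge d(2g-2)+3.$$
Thus $d=1$, $\#\CS_A=2g$ and $\#\CS_B=1$. The image of $(\CS_A,\CS_B)$ is therefore standard.
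\end{proof}

\begin{proof}[Proof of Proposition \ref{criterion}]
Put $C_0=100/\eta$ and consider the cores given by Proposition \ref{exhaustion}. All the screens are empty for $Y_{-1}=\emptyset$, and all are full for $Y_l=M$. Let $k<l$ be the last index for which one of the screens is empty. For each $j$ add up three numbers: the areas of $\partial Y_k$ and of $\partial Y_{k+1}$ over $\CN_\delta(P_j)$, and the volume of $(|Y_{k+1}|\setminus|Y_k|)\cap\CN_\delta(P_j)$. The sum over all $j$ is at most
$$\mu(16\pi r+40r)\le\eta q.$$
So for some $j$ all three numbers are at most $\eta$, and $P_j$ is clear for both cores. If it were empty for $Y_k$, then $|Y_{k+1}|$ would meet each ball $B(x,\delta)$ with $x\in P_j$ in volume at most $2\eta$. Then $P_j$ would be empty for $Y_{k+1}$, contrary to the choice of $k$. Hence $P_j$ is full for $Y_k$, and Lemma \ref{both} applies to $Y_k$.
\end{proof}

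\section{Screens in mapping tori}\label{sec:tori}

Let $F$ be pseudo-Anosov, so that $M(F)$ is hyperbolic by Thurston \cite{Thurston2}. Its fiber subgroup has full limit set and hence is not Fuchsian. We may therefore use the following special case of a theorem of Deroin and Tholozan \cite{DT,Tholozan}.

\begin{thm*}[Deroin--Tholozan, Tholozan]
Let $\mathcal D$ be the set of marked hyperbolic structures on $\Sigma_g$ for which the inclusion of the fiber into $M(F)$ is homotopic to a $\lambda$--Lipschitz map with $\lambda<1$. Then $\mathcal D$ is homeomorphic to Teichm\"uller space.
\end{thm*}

In particular $\mathcal D$ is non-empty and path connected. It is also invariant under $F$. For each structure in $\mathcal D$ we can choose the map to be smooth, $1$--Lipschitz and transverse to $\partial W$.

Let $f$ be a smooth fiber map transverse to $\partial W$. A tube $T$ is \emph{essential} for $f$ if $f^{-1}(\partial T)$ contains an essential curve of $\Sigma_g$. Such a curve is simple, hence primitive, so its image is freely homotopic to the central geodesic of $T$. In particular that geodesic lies in $\ker\pi$.

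\begin{lemma}\label{screen}
There is a screen $P$ with the following property: every point of $\CN_\delta(P)$ is within distance $2\delta$ of $f(\Sigma_g)\cap W$ or of a tube essential for $f$.
\end{lemma}

\begin{proof}
Since $M$ is aspherical, we may redefine $f$ on disks without changing its homotopy class. Consider the maximal disks bounded by inessential curves of $f^{-1}(\partial W)$. The tubes are $\pi_1$--injective, so we can redefine $f$ to map each of these disks into a tube.

The essential curves of $f^{-1}(\partial W)$ cut $\Sigma_g$ into pieces. Outside the disks just considered, each piece maps into $W$ or into a tube $T$. In the second case the whole piece now maps into $T$, so it is an annulus and $T$ is essential. Since $\pi_1(\partial T)\to\pi_1(T)$ is onto, a homotopy in $T$ relative to the boundary of the annulus makes $f$ send a spanning band into $\partial T$. The rest of the annulus is a disk.

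We now have disjoint disks $D_i\subset\Sigma_g$ which map into tubes. Their complement is connected, and it maps into the union of the original set $f(\Sigma_g)\cap W$ and the boundaries of the essential tubes. Let $P$ be a small connected polyhedral neighborhood in $W$ of the image of this complement, such that $R=P\cap\partial W$ is a surface. Compress $R$ in the tubes as far as possible. By the loop theorem we obtain disjoint disks $\Delta$ with $\partial\Delta\subset R$, such that every loop in $R$ which is null-homotopic in its tube is null-homotopic in $R\cup\Delta$. We can then redefine $f$ so that each $D_i$ maps into $R\cup\Delta$. Thus $P$ is a screen.
\end{proof}

\begin{lemma}\label{powers}
For every $n$, the manifold $M(F^n)$ contains $n$ screens with congestion at most $Cg$.
\end{lemma}

\begin{proof}
Regard $M(F^n)$ as the $n$--fold cyclic cover of $M(F)$, and lift to it a thick part of $M(F)$. Fix a structure in $\mathcal D$ and a $1$--Lipschitz map $f\colon\Sigma_g\to M(F)$ as above. Let $f_1,\dots,f_n$ be its lifts and $P_1,\dots,P_n$ the screens given by Lemma \ref{screen}. Fix a point $x$ within distance $\delta$ of the thick part. The ball $B(x,3\delta)$ embeds in $M(F)$ and meets at most one tube.

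For each $j$ such that $f_j(\Sigma_g)$ meets the thick part within $2\delta$ of $x$, choose a point $y_j\in\Sigma_g$ where it does so. If $d(y_i,y_j)<\delta$, then $f_i(y_j)$ and $f_j(y_j)$ both lie in $B(x,3\delta)$ and have the same projection, so $i=j$. Moreover $\Sigma_g$ has injectivity radius at least $10\delta$ at $y_j$, because $f$ is $1$--Lipschitz and $\pi_1$--injective. As $\Sigma_g$ has area $4\pi(g-1)$, there are at most $Cg$ such indices.

Now let $T$ be a tube of $M(F^n)$. The essential curves in the $f$--preimage of the boundaries of the tubes fall into at most $3g-3$ isotopy classes. Each class determines a tube of $M(F)$ whose central geodesic lies in $\ker\pi$. That tube has $n$ distinct lifts, and the maps $f_1,\dots,f_n$ send the class to different ones. So $T$ is essential for at most $3g-3$ of the $f_j$. The two counts together bound the congestion.
\end{proof}

\begin{lemma}\label{distance}
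If $\tau=\tau(F)$ exceeds a universal constant, then $M(F)$ contains at least $c\tau$ screens with congestion at most $Cg^4$.
\end{lemma}

\begin{proof}
We first collect some standard facts. Curve complexes are uniformly hyperbolic \cite{HPW}, so the stable translation length of $F$ differs from $\tau$ by at most a universal constant \cite{CDP}. We may thus assume that $F$ is pseudo-Anosov and that $d(\alpha,F^k\alpha)\ge\tau/2$ for all curves $\alpha$ and all $k\neq0$.

Next let $\alpha$ be a systole of a hyperbolic structure on $\Sigma_g$, and $\beta$ an essential simple curve of length at most $L$. Then $i(\alpha,\beta)\le CL$. If $\alpha$ has length at most $1$, this follows from the collar lemma. Otherwise it holds because consecutive intersections along the geodesic $\beta$ are at least half a systole apart. Recall also that $d(\alpha,\beta)\le2i(\alpha,\beta)+1$, and that $d(\alpha,\beta)\le2$ if $i(\alpha,\beta)<2g-1$, since then the curves do not fill. Hence there is a universal $c_1\ge1$ such that
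\begin{equation}\label{near}
d(\alpha,\beta)\le CL+1\ \text{ always},\qquad d(\alpha,\beta)\le c_1\ \text{ if }L\le2\log(4g).
\end{equation}
Finally, comparing areas shows that the shortest essential loop through any point, which is simple, has length at most $2\log(4g)$.

Join a point of $\mathcal D$ with systole $\alpha_0$ to its $F$--translate by a path in $\mathcal D$. By \eqref{near}, the systoles along this path contain a chain from $\alpha_0$ to $F\alpha_0$ with steps of size at most $c_1$. Put $q=\lfloor\tau/(20c_1)\rfloor$. For $j=1,\dots,q$ we find a structure in $\mathcal D$ with a systole $\alpha_j$ satisfying
$$2jc_1\le d(\alpha_0,\alpha_j)\le(2j+1)c_1\le3\tau/20.$$
Then $d(\alpha_i,\alpha_j)\ge|i-j|$, and $d(\alpha_i,F^k\alpha_j)\ge\tau/5\ge q$ for $k\ne0$. Consequently:
\begin{quote}
$(*)$\ \ for any curve $\beta$ and any $D\ge0$, at most $2D+1$ of the curves $\alpha_j$ are within distance $D$ of the $F$--orbit of $\beta$.
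\end{quote}
Let $f_j$ be the corresponding $1$--Lipschitz maps and $P_j$ the screens given by Lemma \ref{screen}. Fix a point $x$ within distance $\delta$ of $W$.

Suppose that $f_j(\Sigma_g)$ meets $B(x,2\delta)$. A shortest essential loop $\beta_j$ through a preimage point gives an element of $\pi_1(M(F),x)$ of length at most $2\log(4g)+4\delta$. The injectivity radius at $x$ is at least $9\delta$, so by comparing volumes in $\BH^3$ there are at most $Cg^4$ such elements. The element determines the $F$--orbit of $\beta_j$, and $d(\alpha_j,\beta_j)\le c_1$. By $(*)$, this case occurs for at most $Cg^4$ indices.

Suppose instead that the tube $T$ near $x$ is essential for $f_j$, and let $\beta\subset f_j^{-1}(\partial T)$ be an essential curve. The $F$--orbit of its isotopy class is determined by $T$. For $s<\delta$, the $s$--neighborhood of $\beta$ maps into $\CN_\delta(T)$. It therefore carries a cyclic subgroup of $\pi_1(\Sigma_g)$, and has a boundary component homotopic to $\beta$. By the coarea formula, for some $s$ this component has length at most $4\pi(g-1)/\delta$. So $d(\alpha_j,\beta)\le Cg$ by \eqref{near}. By $(*)$, this case occurs for at most $Cg$ indices.
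\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

We begin with Theorem \ref{cheeger}, which needs only Proposition \ref{exhaustion}.

\begin{proof}[Proof of Theorem \ref{cheeger}]
Let $B\subset M$ be a set of volume at least $120r$. The first set $|Y_k|$ containing at least one third of the volume of $B$ contains at most two thirds of it, and it has perimeter at most $8\pi r$.

Taking $B=M$ gives $h(M)\vol(M)\le24\pi r$ when $\vol(M)\ge120r$. When $\vol(M)<120r$, it suffices to note that $h(M)\le C$, as one sees from a ball of radius $\delta$ centered in the thick part.

Now consider an embedded ball of radius $R\ge2$, and let $B$ be its outer shell of thickness $1$. This shell is uniformly bi-Lipschitz to the product of $[0,1]$ with a round sphere of radius $e^R$. If $\vol(B)<120r$, then $e^{2R}\le Cr$. Otherwise we use the relative isoperimetric inequality in this product: a set containing between one and two thirds of the volume of $B$ has perimeter at least $ce^R$. In both cases $e^R\le Cr$.
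\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\CS$ be a generating set of $\pi_1(M(F^n))$ of minimal cardinality $r$. By Lemma \ref{powers} and Proposition \ref{criterion}, there is a universal $C_1$ such that $\CS$ is Nielsen equivalent to a standard generating set whenever $n\ge C_1gr$. So either $r=2g+1$ or $r>n/(C_1g)$. Since $r\le2g+1\le3g$, the condition $n\ge C_1gr$ holds as soon as $n\ge3C_1g^2$. This proves the first part with $C=3C_1$.

For the converse, let $M_0$ be the mapping torus of a pseudo-Anosov map of $\Sigma_2$ acting trivially on homology; such maps exist by \cite{ThurstonBull}. Then $b_1(M_0)=5$. Let $\alpha\in H^1(M_0;\BZ)$ be the class of the fibration. By \cite{ThurstonNorm}, $\alpha$ lies in an open convex cone whose primitive integral classes are all classes of fibrations, and on which minus the Euler characteristic of the fiber extends to a linear function $\|\cdot\|$. The monodromies are pseudo-Anosov because $M_0$ is hyperbolic. Choose an integral class $\beta$ in this cone such that $(\alpha,\beta)\colon\pi_1(M_0)\to\BZ^2$ is onto, and put $b=\|\beta\|$. This is a positive even number, and $\|\alpha\|=2$.

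For $m\ge b$, the class $m\alpha+\beta$ is primitive and its fiber has genus $g=m+1+b/2$. Every large $g$ occurs in this way. Let $F$ be the monodromy, and set $k=\lfloor m/b\rfloor$ and $n=km$. Then $n\ge cg^2$.

The group $\pi_1(M(F^n))$ is the kernel of $m\alpha+\beta$ modulo $km$, and the values of $\beta$ on it form the group $m\BZ$. Hence $M(F^n)$ has a second fibration, whose fiber is a connected cover of degree $n/m=k$ of the fiber of $\beta$. This surface has Euler characteristic $-kb$. Therefore
$$\rank(\pi_1(M(F^n)))\le kb+3\le m+3\le2g.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{curves}]
By Lemma \ref{distance}, Proposition \ref{criterion} applies to every minimal generating set as soon as $\tau(F)\ge Cg^4r$. Since $r\le3g$, the theorem follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AN} M. Ab\'ert, N. Nikolov, \emph{Rank gradient, cost of groups and the rank versus Heegaard genus problem}, J. Eur. Math. Soc. 14 (2012).

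\bibitem{Agol} I. Agol, \emph{Tameness of hyperbolic 3--manifolds}, arXiv:math/0405568.

\bibitem{APV} T. Aougab, P. Patel, N. Vlamis, \emph{Covers of surfaces, Kleinian groups, and the curve complex}, J. Topol. 15 (2022).

\bibitem{BCW} D. Bachman, D. Cooper, M. White, \emph{Large embedded balls and Heegaard genus in negative curvature}, Algebr. Geom. Topol. 4 (2004).

\bibitem{BaSc} D. Bachman, S. Schleimer, \emph{Surface bundles versus Heegaard splittings}, Comm. Anal. Geom. 13 (2005).

\bibitem{Biringer} I. Biringer, \emph{Geometry and rank of fibered hyperbolic 3--manifolds}, Algebr. Geom. Topol. 9 (2009).

\bibitem{BS} I. Biringer, J. Souto, \emph{Ranks of mapping tori via the curve complex}, J. Reine Angew. Math. 748 (2019).

\bibitem{BSthick} I. Biringer, J. Souto, \emph{Thick hyperbolic 3--manifolds with bounded rank}, arXiv:1708.01774.

\bibitem{Bowditch} B. Bowditch, \emph{Some results on the geometry of convex hulls in manifolds of pinched negative curvature}, Comment. Math. Helv. 69 (1994).

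\bibitem{CDP} M. Coornaert, T. Delzant, A. Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer (1990).

\bibitem{DT} B. Deroin, N. Tholozan, \emph{Dominating surface group representations by Fuchsian ones}, Int. Math. Res. Not. (2016).

\bibitem{GT} V. Gadre, C.-Y. Tsai, \emph{Minimal pseudo-Anosov translation lengths on the complex of curves}, Geom. Topol. 15 (2011).

\bibitem{HPW} S. Hensel, P. Przytycki, R. Webb, \emph{1--slim triangles and uniform hyperbolicity for arc graphs and curve graphs}, J. Eur. Math. Soc. 17 (2015).

\bibitem{KW} I. Kapovich, R. Weidmann, \emph{Kleinian groups and the rank problem}, Geom. Topol. 9 (2005).

\bibitem{Kleiner} B. Kleiner, \emph{An isoperimetric comparison theorem}, Invent. Math. 108 (1992).

\bibitem{Lackenby} M. Lackenby, \emph{Heegaard splittings, the virtually Haken conjecture and property $(\tau)$}, Invent. Math. 164 (2006).

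\bibitem{Louder} L. Louder, \emph{Nielsen equivalence in closed surface groups}, preprint.

\bibitem{LS} R. Lyndon, P. Schupp, \emph{Combinatorial group theory}, Springer (1977).

\bibitem{Maggi} F. Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge Univ. Press (2012).

\bibitem{FMorgan} F. Morgan, \emph{Regularity of isoperimetric hypersurfaces in Riemannian manifolds}, Trans. Amer. Math. Soc. 355 (2003).

\bibitem{JMorgan} J. Morgan, \emph{On Thurston's uniformization theorem for three-dimensional manifolds}, in: The Smith conjecture, Academic Press (1984).

\bibitem{Sha} J.-P. Sha, \emph{$p$--convex Riemannian manifolds}, Invent. Math. 83 (1986).

\bibitem{Souto} J. Souto, \emph{The rank of the fundamental group of certain hyperbolic 3--manifolds fibering over the circle}, Geom. Topol. Monogr. 14 (2008), 505--518.

\bibitem{Tholozan} N. Tholozan, \emph{Dominating surface group representations and deforming closed anti-de Sitter 3--manifolds}, Geom. Topol. 21 (2017).

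\bibitem{ThurstonNorm} W. Thurston, \emph{A norm for the homology of 3--manifolds}, Mem. Amer. Math. Soc. 59 (1986).

\bibitem{ThurstonBull} W. Thurston, \emph{On the geometry and dynamics of diffeomorphisms of surfaces}, Bull. Amer. Math. Soc. 19 (1988).

\bibitem{Thurston2} W. Thurston, \emph{Hyperbolic structures on 3--manifolds, II}, arXiv:math/9801045.

\bibitem{White} M. White, \emph{Injectivity radius and fundamental groups of hyperbolic 3--manifolds}, Comm. Anal. Geom. 10 (2002).

\bibitem{Zieschang} H. Zieschang, \emph{\"Uber die Nielsensche K\"urzungsmethode in freien Produkten mit Amalgam}, Invent. Math. 10 (1970).

\end{thebibliography}

\end{document}
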